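\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theo}{Theorem}
\newtheorem{Lem}[Theo]{Lemma}

\begin{document}
\title{On triangular billiards with optimal dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the converse of Veech's theorem for triangles: a rational triangle in
which every direction is periodic or ergodic has the lattice property. The main
step is the determination of all non-lattice triangles whose orbit closure has
rank one.
\end{abstract}

\maketitle

Write $(a,b,c)$ for the triangle with angles $a\pi/n$, $b\pi/n$, $c\pi/n$, where
$n=a+b+c$ and $\gcd(a,b,c)=1$. Kenyon and Smillie \cite{KS} reduced the
classification of acute lattice triangles to a conjecture on residues, which was
proved by Schlage-Puchta \cite{P}. The outcome is the following.

\begin{Theo}\label{old}
An acute scalene rational triangle has the lattice property if and only if it is
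$(3,4,5)$, $(3,5,7)$ or $(2,3,4)$.
\end{Theo}

The lattice property matters because of Veech's theorem \cite{V}: it implies that
the flow in each direction is periodic or uniquely ergodic. Theorem \ref{old}
does not say that the other triangles lack this optimal behaviour. The converse of
Veech's theorem holds in genus two \cite{Mc1,CM}, but it fails for translation
surfaces in general \cite{SW2}, and even for immersed polygons \cite{CW}. A
converse which assumes commensurable moduli is given in \cite{GF}. We prove the
converse for all rational triangles, whether acute, right or obtuse.

\begin{Theo}\label{main}
If a rational triangle does not have the lattice property, then there is a
direction in which its billiard flow is neither periodic nor ergodic with respect
to area.
\end{Theo}

In particular, Theorem \ref{old} remains true when the lattice property is
replaced by the requirement that every direction be periodic or ergodic. We call
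this requirement the {\em dichotomy}. The case $(3,3,4)$ of Theorem \ref{main} is
due to Cheung, Hubert and Masur \cite{CHM}. Most of our work goes into the next
result; the rank is defined below.

\begin{Theo}\label{rank}
The non-lattice triangles whose unfolding has an orbit closure of rank one are
$(1,3,6)$, $(1,3,8)$, and $(m-2,m-2,4)$ with $m\geq5$ odd.
\end{Theo}

No novelty is claimed for these examples; the point is that there are no others.
Lower bounds for the rank were given for many triangles in \cite{MW,LNZ}, see also
\cite{An}, and the orbit closures of right and isosceles triangles were found by
Apisa \cite{Ap}. Further work on orbit closures of polygons is reported in
\cite{H}; we have not seen that work and do not use it. We do not classify the
obtuse lattice triangles, nor do we claim that the direction in Theorem
\ref{main} is minimal. The only computer calculation on which Theorems \ref{main}
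and \ref{rank} depend is the one in \cite{LNZ}.

Let $(X,\omega)$ be a translation surface of area 1, with $\omega=dx+i\,dy$ and
set of zeros $\Sigma$. We write $|A|$ for area and $u_T$ for the horocycle flow,
and ``the orbit'' means $SL_2(\mathbb R)X$. By \cite{EMM}, the closure $M$ of
$GL_2^+(\mathbb R)X$ is an immersed submanifold, given in period coordinates by
$L\otimes\mathbb C$ with $L\subset H^1(X,\Sigma;\mathbb R)$. Its self-crossings
form a proper closed invariant set, which therefore avoids the orbit. The
{\em rank} of $M$ is half the dimension of the image of $L$ in
$H^1(X;\mathbb R)$. Saddle connections or cylinders are {\em $M$-parallel} if they
define proportional functionals on $L$. Let $R$ be the space of functions
$r:\Sigma\to\mathbb C$, modulo constants, whose coboundary $dr$ lies in
$L\otimes\mathbb C$. The surface $X+r$ is obtained by moving the zeros by $r$.

For parallel cylinders $C_j$ we denote by $\ell_j$, $h_j$, $\mu_j=h_j/\ell_j$ and
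$I_j$ the circumference, the height, the modulus and the intersection with the
core. Twisting each $C_j$ by $t_j$ turns changes the periods by
$\xi(t)=\sum t_j\ell_jI_j$, in the direction of the cylinders. The {\em hull} of
a vector is the least rational subspace containing it. If $X$ is horizontally
periodic, then by Kronecker's theorem its horocycle orbit is dense in the torus of
all $X+\xi(t)$ with $t$ in the hull of $\mu$.

For a triangle put $\alpha=a/n$, $\beta=b/n$, $\gamma=c/n$ and
$P(p)=(\{p\alpha\},\{p\beta\},\{p\gamma\})$. Let $S$ be the set of $p\bmod n$ for
which $P(p)$ has positive coordinates with sum 1. If $p$ is a unit, exactly one
of $\pm p$ lies in $S$. Finally, $J(g)$ is the largest difference of consecutive
integers prime to $g$. The following Lemma collects the known facts that we need.

\begin{Lem}\label{facts}
\begin{enumerate}
\item Shearing or stretching all cylinders $M$-parallel to a given one does not
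leave $M$. In particular $\sum h_jI_j\in L$, the sum being over these cylinders.
\item If $M$ has rank at least 2, it contains a horizontally periodic surface with
two horizontal cylinders which are not $M$-parallel.
\item Every horocycle orbit closure contains a horizontally periodic surface.
\item Let $M$ have rank one. Then $X$ is a lattice surface if and only if $R=0$.
The Galois conjugates of the plane spanned by $dx,dy$ in $H^1(X;\mathbb R)$ are
locally constant Hodge substructures over $M$.
\item If the unfolding of a triangle has rank one, $p\in S$ is a unit and
$2-p\in S$, then $2-p\equiv p\pmod n$.
\item If $a\leq b\leq c$, $\gamma>2/3$ and the rank is one, then the triangle is
$(1,1,n-2)$, or $(1,2,n-3)$ with $n$ even, or $(1,4,n-5)$ with
$n\equiv4\pmod 8$, or $(a,b,3b+a)$ with $a\in\{1,2,4\}$, or one of $(1,4,11)$,
$(1,3,16)$, $(2,3,17)$, $(1,4,21)$, $(1,8,19)$, $(3,8,29)$, $(2,11,29)$.
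\item We have $J(g)=2$ for $2\leq g\leq5$, $J(g)=4$ for $g=6,10,12,14$, and
$J(g)\leq g/6+1$ for all other $g$.
\end{enumerate}
\end{Lem}
{\em Proof:} Statements 1 and 2 are due to Wright \cite{W}, and statement 3 to
Smillie and Weiss \cite{SW1}. Statement 4 combines Smillie's theorem on closed
orbits (see \cite{SW1}) with Filip's theorem on real multiplication \cite{F}.
Statement 5 is \cite[Theorem 7.5]{MW}, and statement 6 is \cite[Theorem 4.1]{LNZ}.
The last one follows from Kanold's bound $J(g)\leq2^k$, where $k$ is the number of
primes dividing $g$ \cite{Kan}, and from inspection of $g\leq15$ and $g=30$. \qed

The cross products of the relative periods of $X$ generate a finitely generated
group $G\subset\mathbb R$, which is the same along the orbit. Its algebraic
elements have a common denominator $D$. Hence
\begin{equation}\label{D}
\text{every algebraic $x\in G\setminus\{0\}$ has a conjugate of absolute value
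$\geq1/D$.}
\end{equation}

We begin with the dynamical part of the proof. Non-ergodic directions will come
from a variant of the criterion of Masur and Smillie \cite{MS}.

\begin{Lem}\label{limit}
Let $X$ satisfy the dichotomy. Suppose that $A_k\subset X$ is invariant in the
direction $\theta_k$, and that $|A_k\triangle A|\to0$, where $0<|A|<1$. Then
$\theta_k$ is eventually constant.
\end{Lem}
{\em Proof:} The flows depend continuously on the direction as operators on $L^1$.
So $A$ is invariant in any limit direction, which is therefore periodic, say
horizontal. It suffices to show that $A$ is not a limit of sets invariant in other
directions. Such a set meets all closed leaves of a horizontal cylinder $C_j$ in
the same proportion $t_j$. So $A$ would be a union of cylinders, and each $t_j$
would tend to 1 or 0 accordingly. Some horizontal saddle connection, of length
$\ell$ say, separates a cylinder $C_j\subset A$ from a cylinder
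$C_k\not\subset A$. Then $(1-t_j)\ell_j+t_k\ell_k\geq\ell$, a contradiction. \qed

Call $Z\in M$ generic if parallel saddle connections on $Z$ are always
$M$-parallel. Such surfaces are dense. A {\em class} on $Z$ is the non-empty set of
all cylinders in some direction. Minimal components are the pieces, other than
cylinders, into which the saddle connections of one direction cut the surface.

\begin{Lem}\label{pair}
If $M$ has rank at least 2, some generic $Z\in M$ has two disjoint classes $A,B$
such that $B$ meets every minimal component in the direction of $A$.
\end{Lem}
{\em Proof:} By Lemma \ref{facts}(1), on a generic surface

$(*)$ a class crosses either all or none of the saddle connections and cylinders
in any other direction.

Take the cylinders $C_1,C_2$ of Lemma \ref{facts}(2), and a generic $Z$ nearby. The
shear of the cylinders $M$-parallel to $C_1$ vanishes on $C_2$, so $C_1$ is
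disjoint from the class of $C_2$ on $Z$. By $(*)$, the two classes are disjoint.

Let $Q$ be a minimal component, say horizontal. By Lemma \ref{facts}(3), some
sequence $u_TZ$ tends to a horizontally periodic surface. The cylinders of the
limit give cylinders on $Z$ which avoid the horizontal saddle connections and
nearly fill $Z$. So $Q$ contains cylinders whose areas are bounded below and whose
directions tend to the horizontal. A weak limit of their indicator functions is
invariant, hence has support $Q$. Thus $Q$ contains a cylinder crossing any
finitely many given transverse segments which meet the interior of $Q$. We call it
a long cylinder of $Q$.

For disjoint classes $A,B$, let $Y(A,B)$ be the union of the minimal components in
the direction of $A$ which avoid $B$. Choose $A,B$ so that $Y=Y(A,B)$ consists of as
few triangles as possible when triangulated by saddle connections. Suppose
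$Y\neq\emptyset$, and let $C\subset Y$ be a long cylinder, with class $A'$. By
$(*)$, $A'$ avoids $A$. Let $Q$ be a component meeting $B$. By $(*)$, all cylinders
in the class of a long cylinder of $Q$ cross $B$, and none crosses a saddle
connection parallel to $A$. So this class avoids $Y$, hence $C$, hence everything
parallel to $C$. It follows that all saddle connections parallel to $C$ lie in $Y$.

Now let $Q'$ be a component of $Y(A',A)$. Its long cylinders avoid $A$, so by $(*)$
no saddle connection parallel to $A$ enters $Q'$. Since $\partial Q'\subset Y$, we
get $Q'\subset Y\setminus C$. Thus $Y(A',A)$ has fewer triangles than $Y$, a
contradiction. \qed

\begin{Lem}\label{one}
If $X$ satisfies the dichotomy, then $M$ has rank one.
\end{Lem}
{\em Proof:} Suppose not. Consider a surface of area 1 in $M$ with a family $A$ of
horizontal $M$-parallel cylinders and a disjoint family $B$ of vertical
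$M$-parallel cylinders. Call it {\em admissible} if
\begin{enumerate}
\item[(i)] $|A|,|B|>1/3$, and the moduli of some cylinder in $A$ and some cylinder
in $B$ have product $>D^2$;
\item[(ii)] every horizontal saddle connection not crossing $B$ is $M$-parallel to
$A$;
\item[(iii)] the supremum of the lengths of non-singular horizontal segments
avoiding $\overline{A\cup B}$ is less than a tenth of the least width of a
cylinder in $B$.
\end{enumerate}
Stretching the two classes of Lemma \ref{pair} by large factors and rescaling
gives an admissible surface.

Admissibility is an open condition, if we keep $A$ horizontal and $B$ vertical. To
see this, let $Z_k\to Z$ with $Z$ admissible. A limit of segments on $Z_k$ as in
(iii) is a horizontal chain on $Z$ not crossing $B$. By (ii), the saddle
connections in this chain stay horizontal on $Z_k$. So the segments pass all zeros
of the chain on the same side, and pushing the chain to that side gives a segment
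on $Z$ as in (iii). Hence (iii) persists. The horizontal saddle connections of
$Z_k$ not crossing $B$ then have bounded length. For large $k$ they are therefore
homologous to chains of such saddle connections on $Z$, and (ii) persists too.

So we may assume that $X$ is admissible. By the dichotomy it is a union of
horizontal cylinders $C_j$, and also of vertical cylinders $C'_k$, whose data we
mark by a prime. Let $Y$ be the union of the $C'_k$ crossing $A$, and put
$\rho=|Y\setminus A|>0$. We shall find another admissible surface in the orbit
whose family $A^+$, viewed as a subset of $X$, satisfies
\begin{equation}\label{step}
|A^+|\geq|A|+\rho/3,\qquad |A^+\triangle A|\leq K\rho,
\end{equation}
where $K$ depends only on the stratum. The areas stay below $2/3$, so iteration
gives a Cauchy sequence of distinct unions of parallel cylinders. This contradicts
Lemma \ref{limit}.

Let $E$ be a union of disjoint cylinders on a surface $Z$. Say that $(Z,E)$ is
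{\em reached at cost} $\kappa$ if $Z$ is a limit of surfaces in the orbit whose
corresponding cylinders $E_k\subset X$ satisfy
$\limsup|E_k\triangle A|\leq\kappa$. This property is preserved by
$SL_2(\mathbb R)$ and under limits. Replacing $E$ by $E'$ adds at most
$|E\triangle E'|$ to the cost.

For a partition $\mathcal P$ of the horizontal cylinders, let $U(\mathcal P)$ be the
direct sum of the hulls of the restrictions of $\mu$ to the blocks. Let
$\mathcal P^*$ be the partition of the vertical cylinders according to the linear
function $t\mapsto\xi(t)(C'_k)/\ell'_k$ on $U(\mathcal P)$. We use the same notation
with the two directions exchanged.

Assume that all vertical twists by $U(\mathcal Q)$, with the set $Y$, are reached at
cost $\kappa$. Take $v=\xi(t')$ with $t'\in U(\mathcal Q)$, and put
$v_j=v(C_j)/\ell_j$. Let $\tau>0$ be such that $dx+\tau v$ is positive on the
horizontal saddle connections. The surface $u_T(X+i\tau v/T)$ has periods
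$(dx+\tau v+T\,dy)+i(dy+\tau v/T)$. Write
\[
\frac{T\mu_j}{1+\tau v_j}=N_j+t_j,\qquad N_j\in\mathbb Z,
\]
subtract $N_j$ times the core from a cross curve of $C_j$, and let $T\to\infty$ so
that $t$ converges. The surfaces then converge to the horizontally periodic surface
$X(\tau,t)$ which has the gluing pattern of $X$, real periods $dx+\tau v$ with
$t_j$ additional turns in $C_j$, and heights $h_j/(1+\tau v_j)$. Hence
$(X(\tau,t),A)$ is reached at cost $\kappa+\rho$.

The limit $t=0$ can always be attained. If $t'$ is generic, the level sets of
$v_j$ are the blocks of $\mathcal Q^*$. The functions $1/(1+\tau v_j)$ with distinct
$v_j$ are linearly independent, so for generic $\tau$ the hull of
$(\mu_j/(1+\tau v_j))$ is $U(\mathcal Q^*)$. Letting $\tau\to0$, we reach all
horizontal twists of $X$ by $U(\mathcal Q^*)$ at cost $\kappa+\rho$.

Start from the trivial horizontal partition, which is reached at cost 0, and apply
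$*$ repeatedly. This operation respects refinement, so after a bounded number of
steps we obtain partitions $\mathcal P=\mathcal Q^*$ and $\mathcal Q=\mathcal P^*$
whose twists are reached at cost $O(\rho)$. These twists lie in $L$, so $A$ and $B$
are contained in blocks $\hat A$ and $\hat B$. Taking $t=\mu$ on one block and
$t=0$ elsewhere, we see that all cylinders of a block have the same fraction of
their area in any given block of the other partition.

Suppose that $\mathcal P$ is trivial. Then each block of $\mathcal Q$ takes the same
fraction of every $C_j$. As $\xi(t)(C'_k)/\ell'_k$ is the mean of $t_j/\mu_j$ over
$C'_k$, and so over its block, $\mathcal Q$ is trivial too. Let $i_{jk}$ be the
intersection numbers of the cores. For positive rational $t,t'$ in the hulls of
$\mu,\mu'$ we get
\[
\sum_j i_{jk}t_j\ell_j=\lambda\ell'_k,\qquad
\sum_k i_{jk}t'_k\ell'_k=\lambda'\ell_j .
\]
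Summing against $h'_k$ and $h_j$ gives $\lambda=\sum t_j\ell_j^2$ and
$\lambda'=\sum t'_k\ell_k'^2$. As in Thurston's construction, $\lambda\lambda'$ is
the Perron eigenvalue of an irreducible rational matrix similar to a symmetric one.
It generates a totally real field which contains the ratios of the $\ell_j$, those
of the $\ell'_k$, and by the formulas above all $\ell_j\ell'_k$. Since
$\sum t_jt'_k(\ell_j\ell'_k)^2=\lambda\lambda'$, every conjugate of
$(\ell_j\ell'_k)^2$ is at most $\lambda\lambda'/(t_jt'_k)$. As $t\to\mu$ and
$t'\to\mu'$, this bound tends to $1/(\mu_j\mu'_k)$, which contradicts (\ref{D})
and (i).

So $\mathcal P$ has a block $E\neq\hat A$. By (iii), each horizontal cylinder
outside $A$ has more than $10/11$ of its area in $B$. Therefore
$|\hat B|/|B|=|E\cap\hat B|/|E\cap B|<11/10$, and less than $1/5$ of $A$ lies in
$\hat B$. It follows that $\hat A=A$.

We can now take for $v$ the shear of $A$, and use the limit construction with the
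directions exchanged, $t=0$ and any $\tau>0$. The surface $X(\tau,0)$ consists of
the same rectangles as $X$, with the heights in $A$ multiplied by $1+\tau$ and the
width of $C'_k$ divided by $1+\tau v_k$, where $v_k=|C'_k\cap A|/|C'_k|$. This is an
analytic path in $M$ starting at $X$, so it meets the self-crossings only for a
discrete set of $\tau$. Conditions (i)--(iii) hold along it, because $B$ and the
combinatorics are unchanged and no horizontal length grows. As $\tau\to\infty$,
the area of $A$ tends to $|Y|=|A|+\rho$. These surfaces are reached at cost
$O(\rho)$, and (\ref{step}) follows by openness. \qed

From now on $X$ is the unfolding of a triangle and $M$ has rank one. With
$\zeta=e^{2\pi i/n}$, the absolute periods of $X$ lie in a multiple of
$\mathbb Q(\zeta)$, so ratios of circumferences of parallel cylinders are totally
real. If a surface in the orbit is horizontally periodic and $t$ lies in the hull
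of $\mu$, then $\xi(t)\in L$ vanishes on the cores. Hence
\begin{equation}\label{twist}
\xi(t)=\lambda\,dy+dr,\qquad \lambda=\sum t_j\ell_j^2,\quad r\in R\text{ real}.
\end{equation}

\begin{Lem}\label{cut}
Suppose that some surface in $M$ is cut into two parts by $M$-parallel saddle
connections, and that $R$ does not vanish on one of them, $w$. Then $X$ does not
satisfy the dichotomy.
\end{Lem}
{\em Proof:} Suppose it does. Consider a surface in the orbit with such a cut. Call
it $\varepsilon$-good if the horizontal direction is periodic and transverse to
$w$, the horizontal cylinders crossing the cut have total area $<\varepsilon$, and
$dr(w)\neq0$ for some $r$ occurring in (\ref{twist}).

Let $Z$ lie in the orbit and have a horizontal cut. This direction is not ergodic,
hence periodic. We claim that $Z+r'$ is $\varepsilon$-good if it lies in the orbit,
$\operatorname{Im}dr'(w)\neq0$, and $r'\in R$ is small enough. The cylinders of $Z$
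persist and avoid the cut; let $C_1$ be one of them. The rest of $Z+r'$ consists of
thin cylinders which follow each horizontal saddle connection of $Z$ at most once.
So their circumferences lie in a finite set, and $|I_j(w)|\leq1$. If the last
condition failed, then (\ref{twist}) with $t$ rational and close to $\mu$ would give
\[
\ell_1\,dy(w)=\ell_1\sum_{j\text{ thin}}t_j\ell_jI_j(w)\Big/\sum_jt_j\ell_j^2 .
\]
All conjugates of the right hand side tend to 0 with $r'$, contradicting (\ref{D}).

A cut persists on nearby surfaces, and the orbit is dense among the surfaces of
area 1 in $M$. So the claim provides an $\varepsilon$-good surface $Z$, with
$\varepsilon$ much smaller than the areas of both parts. By Kronecker's theorem and
(\ref{twist}), there are arbitrarily large $T$ with $u_TZ=Z+r'$, where $r'$ is real
and arbitrarily small and $dr'(w)\neq0$. The parts of $Z+r'$, viewed in $Z$, are
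invariant in a new direction. They agree with the parts of $Z$ on the horizontal
cylinders avoiding the cut, so they differ from them by area $<\varepsilon$. Apply
the element of $SL_2(\mathbb R)$ which makes the cut of $Z$ horizontal. By the
claim, $Z+r'$ becomes $\varepsilon/2$-good. Iteration contradicts Lemma
\ref{limit}. \qed

We turn to Theorem \ref{rank}. The vertices are named $a,b,c$. For a vertex $s$ we
put $\sigma=s/n$, $g=(s,n)$ and $m=n/g$. The rotation $\Phi$ of $X$ with
$\Phi^*\omega=\zeta\omega$ permutes the $g$ points over $s$ cyclically, and these
points are zeros if and only if $s\nmid n$.

The space $R$ is spanned by eigenvectors, $r\circ\Phi=\zeta^jr$, and conjugation
exchanges $j$ and $-j$. If $j=0$, then $r$ has a constant value $r_s$ on the zeros
over each vertex $s$. If $j\neq0$, then $r$ is supported over a single vertex
$s\nmid n$, and $m\mid j$. If $n$ is even, the involution $\Phi^{n/2}$ persists on
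$M$ and acts on $L$ as $-1$, so $j$ is odd. Thus $j=0$ occurs only for odd $n$, and
for $j\neq0$ the number $m$ is always odd.

Lemma \ref{facts}(5) comes from the first variation of the periods along the orbit.
We use variations of all orders along $R$.

\begin{Lem}\label{res}
Let $p\in S$ be a unit, and let $r\in R$ be a non-zero eigenvector.
\begin{enumerate}
\item If $j=0$, $2p\not\equiv1$, and $P(p)$ is smaller than $P(1)$ in the
coordinates at two vertices $s,s'$, then $r_s=r_{s'}$.
\item Let $r$ be supported over $s\nmid n$. Let $x$ and $y$ be the coordinates of
$P(p)$ at $s$ and at another vertex, with angle $\theta\pi$. Put $x^*=x$ if
$x\notin\sigma\mathbb Z$. Otherwise assume $(1-y)(1+\sigma)\neq(1-\theta)(1+x)$, and
put $x^*=x+1$. Let $0<k\sigma-x^*<1$, $|i|\leq k$ and $i\equiv k\pmod2$. Then
$q=k+ij-p$ is not in $S$, unless $q\equiv p$.
\end{enumerate}
\end{Lem}
{\em Proof:} The $\zeta^q$-eigenspace $H_q\subset H^1(X;\mathbb C)$ has dimension at
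most 1. For $q\in S$ it is spanned by the Schwarz--Christoffel form $\omega_q$ of
the triangle $P(q)$; thus $\omega_p=u^{x-1}(1-u)^{y-1}du$. By Lemma
\ref{facts}(4), the surface $X+tr$ carries a holomorphic form $\omega_p(t)$ with
class in $[\omega_p]+H_{-p}$. Identify these surfaces isometrically away from the
zeros. For $k\geq1$ the derivative $\partial_t^k\omega_p$ at $t=0$ is a meromorphic
form without residues, with class in $H_{-p}$. Let $F$ be a local primitive of
$\omega_p(t)$. Since $H_{-p}$ pairs only with $H_p$, the bilinear relations give
\begin{equation}\label{sum}
\sum_{w\in\Sigma}\operatorname{Res}_w\big((\partial_t^kF)\,\omega_q\big)=0
\qquad(q\in S,\ q\not\equiv p).
\end{equation}
Near $w$, in the flat coordinate $z$, we have $F=E(z-tr(w),t)$, where $E$ is a power
series in $t$ and a root of its first argument. With $E_l=\partial_t^lE(z,0)$ we
get
\begin{equation}\label{leib}
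\partial_t^kF=\sum_l\binom kl(-r(w)\partial_z)^{k-l}E_l .
\end{equation}

For $k=1$, equation (\ref{sum}) reads
$\sum r(w)\operatorname{Res}_w(\omega_p\omega_q/\omega)=0$. In the first statement
$q=1-p$ lies in $S$, and $\omega_p\omega_q/\omega=du/(u(1-u))$ has its poles over
$s$ and $s'$. Hence $r_s=r_{s'}$.

For the second statement, compare the expansions of $F$ and $z$ in $u$. At $t=0$,
$F$ is a multiple of
\[
z^{x/\sigma}\Big(1+x\Big(\frac{1-y}{1+x}-\frac{1-\theta}{1+\sigma}\Big)u+\dots\Big),
\]
where $u$ has order $z^{1/\sigma}$. So $\nu=x^*/\sigma$ is the least non-integral
exponent of $F$.

We claim that $\partial_t^l\omega_p=0$ for $1\leq l<\nu$. If this holds below $l$,
then $E_l=\partial_t^lF+r(w)^l\partial_z^lF$, so $\partial_t^lF$ is bounded. Thus
$\partial_t^l\omega_p$ is holomorphic with an antiholomorphic class, and vanishes.
Therefore $E_l=r(w)^l\partial_z^lF$ up to a constant for $l<\nu$, and (\ref{leib})
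becomes
\[
\partial_t^kF=\pm\binom{k-1}{\lfloor\nu\rfloor}r(w)^k\,\partial_z^kF
+O\big(|z|^{\lceil\nu\rceil-k}\big).
\]
The main term has exact order $z^{\nu-k}$. If $q\in S$, the primitive of $\omega_q$
has exact order $z^{k-\nu}$. So the residue at $w$ is $r(w)^kC(w)$, where
$C(w)\neq0$ and $C\circ\Phi=\zeta^{p+q-k}C=\zeta^{ij}C$. The same calculation
applies to $r+\lambda\bar r$. Comparing powers of $\lambda$ in (\ref{sum}), we find
that $r^{(k-i)/2}\bar r^{(k+i)/2}C$ has sum zero over $s$. But this function is a
non-zero constant there. \qed

We call $P(p)=(x,y,z)$ a {\em point} if $p\in S$ is a unit. In numerical examples we
multiply its coordinates by $n$. Lemma \ref{facts}(5) implies the following.

(I) No point other than $P(1)$ has $x<2\alpha$, $y<2\beta$ and $z<2\gamma$.

(II) If $4\nmid n$, no point with $z<2\gamma-1$ has $x<2\alpha$ or $y<2\beta$.

In a right triangle whose smallest entry $a$ does not divide $n$, a point with
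$x=(a,n)/n$ violates (I). An isosceles triangle $(t,t,s)$ has the points
$(t',t',n-2t')$, where $t'<n/2$ is any unit. By (I), $t=1$ if it is obtuse, and $t$
is the largest such unit if it is acute. What remains are the triangles
$(m-2,m-2,4)$, the right triangles with an acute angle $\pi/k$, and the isosceles
triangles with apex or base angle $\pi/k$. The last two kinds have the lattice
property \cite{V,Vo,KS}.

So let $a<b<c$ and $\gamma\neq1/2$, put $\delta=\alpha+\beta$, and suppose that $R$
contains an eigenvector $r\neq0$.

If $\gamma>2/3$, then $n$ is even by Lemma \ref{facts}(6), and we need a vertex
$s\nmid n$ with $m$ odd. This leaves the following cases, each of which contradicts
Lemma \ref{res}(2).
\[
\begin{array}{l|c|c|c|c|c}
 & s&j&k&p&q\\\hline
(1,b,3b+1),\ b\geq3\text{ odd}&c&n/2&1&n/2-2&3\\
(1,b,3b+1),\ b\geq4\text{ even}&b&n/2&3&n/2-4&7\\
(1,3,16)&c&\pm5&1&7&9\\
(1,4,21)&b&13&3&7&9\\
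(1,8,19)&b&\pm7&2&11&5
\end{array}
\]
Henceforth $\delta\geq1/3$, and so $\beta>1/6$.

We record three tools; arcs are taken modulo 1. First, in Lemma \ref{res}(2) put
$\eta=j\theta$. A unit $p$ lies outside $S$ if and only if $y\in(-x,0)$. For
$p\in S$ the conclusion reads
\begin{equation}\label{arc}
y\in k\theta+i\eta+[0,k\sigma-x^*],
\end{equation}
unless $q\equiv p$. We call the latter case exceptional. For $x^*=x$ it requires
$2x=k\sigma$.

Second, as $p$ runs over the units with a given coordinate $x$ at a vertex $s$, the
coordinate $y$ runs over a set $Z(x)$ containing a translate of $\{l/g:(l,g)=1\}$.
If a prime $\ell$ divides $g$, then with each element $Z(x)$ contains all but at
most one of its translates by multiples of $1/\ell$, and all of them if
$\ell^2\mid n$. For $g\geq3$ it does not fit into an arc shorter than $1/3$.

Third, let $r$ be supported over $s$, with $\sigma<1/2$ and $j\in\{0,n/2\}$. Put
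$l'=l$ for odd $n$; for even $n$ let $l'$ be the odd one of $l$ and $l+n/2$. Apply
Lemma \ref{res}(2) to whichever of $\pm2'$ lies in $S$. The extra hypothesis holds
for $2'$: taking $\theta<1/2$ we have $y\in\{2\theta,2\theta\pm1/2\}$, and equality
would force $2\theta+\sigma=1$. We obtain
\begin{equation}\label{rev}
l'\notin S\quad\text{whenever }1<l\sigma<2,
\end{equation}
unless $l'\equiv-2'$. This exception needs $s=2$ and $l=n-2$, or $s=4$ and
$l=n/2-2$.

{\em We first exclude $j=0$.} Here $n$ is odd, and we normalise $r_c=0$. Suppose
that $a\nmid n$ and $r_a\neq0$, and put $g=(a,n)$. There is a point with
$x=g/n\leq1/7$. No point has $z\geq2\gamma$, for we could double it until
$1-2\gamma<x+y\leq2-4\gamma<2\alpha$, against (I). So (I) gives $y\geq2\beta$ for
every point with $x=g/n$, and hence $z<\gamma$.

By Lemma \ref{res}(1), the only such point is
$(\alpha/2,(1+\beta)/2,\gamma/2)$. Thus $a=2g$, $b$ is odd and $\beta\leq1/3$. The
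other elements of $Z(g/n)$ lie in $(-g/n,0)$. So either $g=1$, or $g=3$ and
$n\in\{3b+6,3b+12\}$. The only acute solution is the lattice triangle $(2,3,4)$.

In the obtuse case we show that $r_b=0$ if $b\nmid n$. Put
$l=\lceil1/\beta\rceil$. If $l\delta\geq2$, then $l\geq5$, $\beta<1/4$ and
$\alpha>3\beta/5$. This leaves only $(2,3,8)$ and $(6,7,20)$, and for these
$l\delta<2$. So always $l\delta<2$, whence $l\in S$ and $l\alpha<1$. Run the proof
of Lemma \ref{res}(2) with $p=2$, $q=l$ and $k=l+2=\lceil\nu\rceil$. Over $a$, all
non-integral exponents of $F$ exceed $k$. Hence the derivatives of order less than
$k$ still vanish, and $\partial_t^kF$ has no pole over $a$. Now (\ref{sum}) gives
$r_b=0$.

So $r$ is supported over $b$, or the triangle is obtuse and $r$ is supported over
$a$. Let the triangle be obtuse, so that $-2\notin S$, and put
$l=\lceil1/\sigma\rceil$. By (\ref{rev}), $l\notin S$.
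\begin{itemize}
\item For $s=a$ this means $l\beta\in(-\alpha,0]$ modulo 1, and then $l+1\in S$.
\item For $s=b$ it means $2-l\beta\leq l\alpha\leq1$. Then $\beta<1/4$ and
$\alpha>3\beta/5$, and the first of $l+1$, $l+2$ which exceeds $1/\alpha$ lies in
$S$.
\end{itemize}
Both contradict (\ref{rev}).

In the acute case, $3\in S$ if $\beta>1/3$. If $\beta<1/3$, then $4\in S$ for
$\alpha>1/4$, and $5\in S$ for $1/5<\alpha<1/4$. All these contradict (\ref{rev}).
For $\beta<1/3$ and $\alpha\leq1/5$, use Lemma \ref{res}(2) with $p=-4$, $k=3$,
$q=7$.

{\em Next let $2j\not\equiv0$ and $\sigma<1/2$.} We use the coordinates of Lemma
\ref{res}(2). Here $g\geq3$, and for even $g$ the number $g\eta$ is odd. Let $u$ be
the distance from $2\eta$ to $\mathbb Z$; thus $u\geq1/g$, and $u\geq2/g$ for even
$g$. Put $Z=Z(1/m)$, $I_0=(-1/m,0)$ and $I_\pm=\theta\pm\eta+[0,\sigma-1/m]$.

Assume $s\geq3g$, so that $m\geq7$. By (\ref{arc}), $Z$ lies in the two arcs $I_0$
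and $I_+\cap I_-$. The second is non-empty, and their total length is $\sigma-u$.
So the two largest gaps of $\{l/g:(l,g)=1\}$ add up to more than $1/2+u$. By Lemma
\ref{facts}(7) and inspection of $g=4,5,10,12,14$, we have $g=3$ or $6$. Then
$u=1/3$, $\sigma-1/m\geq1/3$, and $Z$ consists of some $y_1\in I_0$ and some
$y_2=y_1\pm1/3\in I_+\cap I_-$. In particular $3\nmid m$.

For $g=3$ we get $y_1=y_2\pm\eta\in\theta+[0,\sigma-1/m]$, which is disjoint from
$I_0$. For $g=6$ we have $s\neq4g$, as otherwise $m=9$. The substitution
$p\mapsto2p+n/2$ shows that $Z(2/m)$ contains $y=2y_1+1/2$ and one of $y\pm1/3$.
Applied to $y$, (\ref{arc}) gives $\sigma-2/m\geq1/3$, so $m>12$. Hence neither
element lies in $(-2/m,0)$. By (\ref{arc}) both lie in one arc of length less than
$1/6$, which is absurd.

Assume $s=2g$. An element of $Z$ which is exceptional for $k=i=1$ is not
exceptional for $i=-1$, so it lies in $I_-$. Two such elements would differ by
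$1/2$. Hence $Z$ is covered by $I_0$, $I_+$ and one more element, and both arcs
have length $1/m\leq1/5$. Counting translates by $1/\ell$, $1/4$ or $1/9$ shows
that $g$ is not divisible by a prime $\ell\geq5$, by 8 or by 9. (For $\ell=m=5$,
all five translates occur.)

With $k=2$, (\ref{arc}) puts three numbers spaced by $2\eta$ into an arc of length
$3/m$. This excludes $g=3$ and $g=6$, and for $g=4$ it forces $m=5$. For $g=12$, two
elements of $Z$ lie in the same arc $I_0$ or $I_+$, so again $m=5$. In both cases
$u\geq1/6$, and so (\ref{arc}) with $k=2$ allows no point with $x=3/5$. Such a point
exists for $g=12$, since $J(12)/12<2/5$. It also exists for $(3,8,9)$ and
$(5,7,8)$, with $p=9$. The last triangle, $(1,8,11)$, is excluded by $k=1$, $p=3$,
$q=13$.

{\em Now let $2j\not\equiv0$, $s=c$ and $\gamma>1/2$.} Choose the sign of $j$ so that
$\eta=\{j\alpha\}<1/2$. For a point $(x,y,z)$ with $z<\gamma$, the case $k=1$ of
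(\ref{arc}) says
\begin{equation}\label{obt}
\pm\eta\notin(x-\alpha,\,1+\beta-y).
\end{equation}
Let $Z$ be the set of all $\{p\beta\}$, where $p$ is a unit with
$\{p\gamma\}=\delta$. By (\ref{obt}) for $-\eta$, only exceptional elements of $Z$
lie between $\max(0,\eta-\alpha-\delta)$ and $\min(\beta+\eta,\gamma)$. This interval
has length $\beta+\eta$ or length greater than $1/2$.

If $\gamma\neq2/3$, there are no exceptional elements. So $g\in\{3,6\}$, or
$\beta+\eta\leq J(g)/g$ and $g\in\{4,5,10,12,14\}$.
\begin{itemize}
\item For $g=3,5$, the point $P(2)$ and (\ref{obt}) give $\eta\leq\alpha<1/4$. Then
$g=5$ and $\beta\leq1/5=\eta\leq\alpha$, which is false.
\item For $g=4,12$ we have $\beta\leq1/4$. One of $2\pm n/4$ gives the point
$(2\alpha+1/4,2\beta-1/4,2\gamma-1)$, which violates (\ref{obt}).
\item For $g=6,10,14$ we have $\eta=1/g$. If $\beta>1/4$, the point
$(2\alpha+1/2,2\beta-1/2,2\gamma-1)$ violates (\ref{obt}). Otherwise apply
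(\ref{arc}) with $k=2$ to the point $(1/2-2\alpha,1/2-2\beta,2\delta)$. It shows
that $(1/2-4\alpha,4\beta-1/2)$ contains neither 0 nor $2/g$. But this interval is
longer than $1/3$, its right end is positive, and its left end is less than $1/6$,
and at most $1/42$ if $g=14$.
\end{itemize}

Let $\gamma=2/3$, so that $n=3g$. If $n$ is odd, then $p=1/2$ and one of
$q=1/2\pm j$ lie in $S$, against Lemma \ref{res}(2). So $g$ is even. The only
possible exceptional element in the above interval is its midpoint
$(\beta+\eta)/2$. The elements of $Z$ in $(-1/3,0)$ are the numbers $-y$, where
$(x,y,2/3)$ is a point. For each such point other than $P(1)$, (\ref{arc}) with
$k=3$ gives
\begin{equation}\label{three}
x\in3\alpha+i\eta+[0,1/3]\qquad(i=\pm1,\pm3).
\end{equation}
This forces $\eta\leq1/18$ or $\eta\geq4/9$.

Suppose $\eta>1/18$. If $\eta\geq4/9$ or $\eta>\alpha+1/3$, take half of the
interval. Otherwise take the arc from $-\beta$ to $(\beta+\eta)/2$. Either way $Z$
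has a gap longer than $1/4+1/(2g)$, so $g\in\{4,6,10,12\}$. For $g=12$, the set $Z$
is invariant under translation by $1/6$, which is impossible. For $g=10$ we have
$\eta\leq3/10$; the gap exceeds $2/5$ for $(1,9,20)$, and $(3,7,20)$ has the point
$(9,1,20)$. For $g=6$ the triangle is $(1,5,12)$, and $j=\pm3$ is excluded by $k=1$,
$p=5$, $q=11$. For $g=4$ we obtain $(1,3,8)$, with $j=\pm3$.

Suppose $\eta\leq1/18$, so that $g\geq18$. If $\beta\leq1/4$, then
$\alpha\geq1/12$, and (\ref{three}) gives $x\geq3\alpha+3\eta$. So the gap of $Z$ to
the right of $-\beta$ is at least $\min(2\alpha+3\eta,(3\beta+\eta)/2)>1/6+1/g$,
against Lemma \ref{facts}(7). Let $\beta>1/4$. If $4\nmid n$, the point
$(2\alpha+1/2,2\beta-1/2,1/3)$ violates (\ref{obt}) for $-\eta$ and is not
exceptional. If $4\mid n$, the point $(1/2-\alpha,1/2-\beta,1/3)$ must be
exceptional for $-\eta$, so $\eta=3\alpha$. Then $\alpha<1/30$, and the point
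violates (\ref{obt}) for $+\eta$.

{\em It remains to treat $j=n/2$.} Here $n\equiv2\pmod4$, $s$ is even, the other two
entries are odd, and $p\mapsto2p+n/2$ permutes the units. We call this map doubling.

Let $s=a$, with the triangle acute. Put $e_1=1/2-\beta$ and $e_2=1/2-\gamma$. For
$k=1$, the exceptional point $(\alpha/2,\beta/2+1/4,\gamma/2+1/4)$ would violate
(I). So every unit with $x<\alpha$ has $y\in[-e_1,e_2-x]\cup(-x,0)$. For $x=1/m$
this set lies in an arc of length $\alpha<1/3$, hence $g=2$. As $b<c<n/2$ are all
odd, we have $a\geq6$, so the condition also applies to the double of a unit with
$x=1/m$. But then $2y+1/2$ is at least $1/2-2e_1>e_2$, and at most
$\max(1/2,1/2+2e_2-2x)<1-\max(e_1,2x)$. This is a contradiction.

Let $s=a$, with the triangle obtuse. Put $e=\gamma-1/2$,
$l_1=\lceil1/\alpha\rceil\geq5$ and $x=l_1\alpha-1$. By (\ref{rev}), $1/2+le$ lies
in $[1-l\alpha,0]$ modulo 1. For $l=l_1$ and $l=l_1+1$ this gives $e\leq x$, and then
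$1/2-x\leq l_1e\leq1/2$. These inequalities exclude $a=4$, where $x=1/m$, $e\geq1/m$
and $l_1=(m+1)/2$. They also give $l_1(1/2-\beta)\geq3/2$, so $l_1\geq6$.

Let $l$ be least with $le>1/2$. If $l_1\geq7$, then $e>2\alpha/7$ and $l\leq l_1+4$.
If $l_1=6$ and $e>1/18$, then $l\leq9$. In both cases $l\alpha-1+e<1$, so $l'\in S$,
against (\ref{rev}). Otherwise $7/36\leq\alpha<1/5$ and $11/45<\beta<1/4$, and the
point $P(16')=(16\alpha-3,16\beta-7/2,16\gamma-17/2)$ violates (I).

Let $s=b$. If $\beta>1/3$, then $3\in S$, against (\ref{rev}). So $\beta<1/3$. If
the triangle is acute, then $4'\in S$ for $\gamma>3/8$, while for $\gamma<3/8$ we
use Lemma \ref{res}(2) with $p=-4'$, $k=3$, $q=7$. If $\delta<2/5$, then $5\in S$ for
$\beta>1/5$, and $6'\in S$ for $\beta<1/5$. This contradicts (\ref{rev}), except for
$(1,4,9)$, where $4'\in S$ does.

So let $2/5\leq\delta<1/2$. The quantity $\tau=1/2-z$ modulo 1 is linear in $p$
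modulo $n/2$. By (\ref{arc}), every unit with $y<\beta$ satisfies
\[
\tau\in[\alpha+y,\delta]\cup(1/2,1/2+y),
\]
unless $y=\beta/2$ and $2\tau\equiv\delta-1/2$.

Assume $b\geq3g$, and double a unit with $y=1/m$ as long as $y<\beta$. The second
interval can occur only for the last term, since it doubles into $(0,2y)$. Hence
$g=2$, and $\tau=uy$ along the whole sequence for some integer $u$. The last term
gives $u\beta\leq4\delta$, and $p=1$ gives $u\beta\equiv\delta-1/2$. Thus
$(u-1)b=n/2+a$, and $u-1\in\{2,3\}$. The first term gives $a\leq2(u-1)$. The only
solutions are $(3,8,15)$ and $(5,6,15)$.

If $b=2g$, then $m$ is 7 or 9. The set $Z(1/m)$ lies in two arcs of length $1/m$ and
a pair of antipodal elements, so $g\mid6$. This gives $(5,12,25)$, $(7,12,23)$ and
$(11,12,31)$. These five triangles have, respectively, the points $(11,12,3)$,
$(1,22,3)$, $(1,36,5)$, $(7,18,17)$ and $(1,6,47)$, which violate (I) or (II).

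Let $s=c$, and put $W=(\alpha/2+1/4,\beta/2+1/4,\gamma/2)$. The case $k=1$ of Lemma
\ref{res}(2) says:

(III) Every point other than $W$ with $z<\gamma$ has $x\geq\alpha+1/2$ or
$y\geq\beta+1/2$.

Suppose the triangle is acute. If $\alpha>1/4$, the point
$P(-4')=(3/2-4\alpha,3/2-4\beta,2-4\gamma)$ violates (I). So $\alpha<1/4$. Applying
(III) to $P(-2')=(1/2-2\alpha,3/2-2\beta,1-2\gamma)$ gives $\beta\leq1/3$. Then
$\alpha>1/6$, so $W$ is not a point, by (I). Applying (III) to $P(-4')$ now gives
$\alpha\leq1/5$.

Write $\alpha=1/6+d$, $\beta=1/3-d'$ and $\gamma=1/2-e$, where $d=d'+e\leq1/30$. Let
$l$ be the least power of 4 with $ld>1/6-d$, so that $ld\leq2/3-4d$. The point
$P(-l')=(5/6-ld,\,1/6+ld',\,le)$ satisfies neither alternative in (III), so
$le\geq\gamma\geq7/15$. But then $P((l/2)')=(ld/2-1/6,\,1/6-ld'/2,\,1-le/2)$ is a
point violating (I).

Suppose the triangle is obtuse. By (III), there is no point
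$(\alpha+t,\beta,\gamma-t)$ or $(\alpha,\beta+t,\gamma-t)$ with $0<t<1/2$. So the only
prime which can divide $(ab,n)$ is 3, and then $9\nmid n$. Put
$h=(b,n)\in\{1,3\}$, and note that $b>2h$. Take a unit $p$ with $pb\equiv n/2-2h$.
By (III), $-p\notin S$. So $p\in S$, and (III) shows that $a_1=n\{p\alpha\}$
satisfies one of
\[
a_1\leq a+b-n/2+2h\leq2h-1,\qquad n/2+a\leq a_1\leq n/2+2h-2,
\]
unless $P(p)=W$. In that case $b=n/2-4h$, $a<4h$ and $a_1=n/4+a/2$.

If $h=3$, then $n\geq30$, and there are two values of $a_1$, differing by $n/3$. One
of them must come from $W$. If the other is larger, then $n+6a\leq48$, which forces
$\delta<1/3$. If it is smaller, then $n/6+2\leq a\leq11$ and $a<n/2-12$, so $n=54$.
Both are excluded.

Hence $h=1$. If $a_1=1$, then $c=n/2+1\equiv pc$, so $p=1$, and the triangle is
$(1,n/2-2,n/2+1)$. Otherwise $b=n/2-4$ and $a\in\{1,3\}$.

For $a=3$ and $3\nmid n$, the same argument with $a$ and $b$ exchanged gives
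$a\geq n/2-4$, which is false. For $a=3$ and $3\mid n$ we have $n\geq30$, and the
point $(\alpha,\beta-1/3,\gamma+1/3)$ violates (I). For $a=1$ and $n>18$, take
$p=(n\pm1)/3$ if $3\nmid n$, and otherwise the first unit among $n/3-1$ and $n/3-3$.
The point $(p,3n/2-4p,3p-n/2)$ violates (III).

{\em We are left with $(1,5,12)$ and the triangles $(1,n/2-2,n/2+1)$.} For these,
$R$ is spanned by the function which is alternately $\pm1$ over $c$ and vanishes over
$b$. We look at their cylinders.

Write $c=n/2+w$ and $\varphi=\pi/n$. The $2n$ triangles around the vertex $a$ form a
star polygon with vertices $V_k$ at angle $k\varphi$ from the vertical. After scaling,
these vertices lie alternately over $c$ and $b$, at distances $1/\cos w\varphi$ and
$1/\cos(w+1)\varphi$ from the centre. Let $d$ be the side length. If $V_k$ lies over
$c$, the side $V_kV_{k+1}$ has its normal at angle $(k-w)\varphi$. It is glued to
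$V_{k+n-2w}V_{k+n-2w-1}$ by a translation of length 2 along this normal. Let $\Pi_k$
be the trapezoid $V_{-k}V_kV_{k+1}V_{-k-1}$.

For $w=1$, put $V_0$ over $c$. The horizontal lines through $\Pi_2$ cross the sides
$V_kV_{k+1}$ with $k=2,n-2,4,n$ and then close up. They form a cylinder of modulus
\[
\frac{d\sin\varphi}{4(\sin\varphi+\sin3\varphi)}=\frac d{16\cos^2\varphi}.
\]
Let $n\geq14$. For $k=6$ and $k=8$, the set $\Pi_k\cup\Pi_{n+2-k}$ is a cylinder of
height $d\sin(k-1)\varphi$ and modulus $d/4$ or $d/2$, with $c$ on one boundary and
$b$ on the other. The direction is periodic, as is every cylinder direction in rank
one \cite[Theorem 1.5]{W}. The last two moduli are commensurable, so in
(\ref{twist}) the ratio $t_j/\mu_j$ is the same for both cylinders. Their heights
differ, so $r=0$. Hence all moduli are commensurable, which is false because
$\cos^2\varphi$ is irrational. Thus $n=10$, and the triangle is $(1,3,6)$.

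For $(1,5,12)$, put $V_0$ over $b$. The horizontal saddle connection $V_{-7}V_7$
joins zeros of opposite sign, so again $r=0$ in (\ref{twist}). But
$\Pi_{11}\cup\Pi_{13}$ is a cylinder of modulus $d/4$, while the lines through
$\Pi_5$ cross the sides with $k=5,15,9,19$ and form a cylinder of modulus
$d/(16\cos^2(\pi/9))$. This is again a contradiction.

We have shown that a non-lattice triangle of rank one is among those listed in
Theorem \ref{rank}. It remains to check that these are non-lattice and of rank one,
and that Lemma \ref{cut} applies to them. By Lemma \ref{one}, this will also prove
Theorem \ref{main}.

The unfolding of $(m-2,m-2,4)$ is a double cover of the double regular $m$-gon,
branched over the two centres. So it has rank one, and it is not a lattice surface
\cite{HS}. It consists of two cones of angle $4\pi$, with the $i$-th side of one
glued to the $i$-th side of the other. Cut each cone along the two parallel radii
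which separate the first $m$ sides from the last $m$. This disconnects the surface.
The four radii are $M$-parallel, since they are permuted transitively by the deck
transformation and $\Phi^{n/2}$, which persist on $M$. Finally, $R$ moves the centres
relative to the other zeros.

For $(1,3,6)$ and $(1,3,8)$, the set $S$ has exactly two odd elements. So the Prym
variety of $\Phi^{n/2}$ has dimension 2, and $\omega$ is an eigenform for its real
multiplication by $\Phi+\Phi^{-1}$. The rank is therefore one \cite{Mc2}.

For $(1,3,6)$, the cylinder through $\Pi_2$ and the cylinder $\Pi_6$ have
incommensurable moduli, so the triangle is not a lattice triangle. Let $e_k$ be the
horizontal saddle connection $V_{-k}V_k$ for $2\leq k\leq8$, and let $e_0$, $e_{10}$ be
the horizontal loops through $V_0$, $V_{10}$. The horizontal cylinders, listed as
(bottom; top), are
\[
C_1=(e_4;e_3),\qquad C_2=(e_{10};e_4,e_8),\qquad C_3=(e_3,e_5;e_2,e_{10}),
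\]
together with their images under $\Phi^5$. This map exchanges top with bottom and
$e_k$ with $e_{10-k}$. The segment $e_5$ is twice as long as $e_2$. Let
$E\subset C_3$ be a parallelogram with one half of $e_5$ as bottom and $e_2$ as top.
Then $C_1\cup C_2\cup(C_3\setminus E)\cup\Phi^5E$ is bounded by three parallel saddle
connections. Two of them are exchanged by $\Phi^5$, and the third is homologous to
their sum. So they are $M$-parallel. The first two join $b$ to $c$, so $R$ does not
vanish on them.

The unfolding of $(1,3,8)$ is a regular 12-gon of side 1 together with three squares,
each glued to every third side. Number the vertices cyclically, with vertex 0 at the
top. Then vertex $i$ is the zero $z_{i\bmod4}$. There are five horizontal cylinders,
of which we need three.
\begin{itemize}
\item The cylinder $C_1$, between the levels of the vertices 1 and 2, has height
$\sin45^\circ$.
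\item The cylinder $C_2$, between the levels of the vertices 5 and 6, has height
$\sin15^\circ$ and circumference $\sqrt3\,\ell_1$.
\item The bottoms of $C_1$ and $C_2$ are loops at $z_2$, which together form the top
of a cylinder $C_3$ of height $\sin45^\circ$.
\end{itemize}
Thus $\mu_1/\mu_3=1+\sqrt3$, so the triangle is not a lattice triangle, and $R$
consists of all $r$ with $r(z_{i+2})=-r(z_i)$.

The tops of $C_1$ and $C_2$ each pass once through $z_1$ and once through $z_3$.
Lower $z_3$ and raise $z_1$ by slightly more than the height of $C_2$; no zeros
collide. Now $C_1$ is bounded by a loop $e$ at $z_2$ and a loop $e'$ at $z_3$, and
$C_2$ has been replaced by two nearly horizontal saddle connections. Let $f$ be the
one which rises from $z_3$ to $z_2$. Then $f$ followed by $e$ spans a triangle below
$f$, and $e'$ followed by $f$ spans a triangle above $f$. These triangles and $C_1$
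form a torus with a slit, bounded by two homologous saddle connections from $z_3$ to
$z_2$. So Lemma \ref{cut} applies in this case too, and Theorems \ref{main} and
\ref{rank} are proved.

\begin{thebibliography}{99}
\bibitem{An} D. K. Angdinata, E. Chen, K. Ono, J. Thorner, J. Zhang, J. Zhang, On the
paucity of lattice triangles, arXiv:2603.23928.
\bibitem{Ap} P. Apisa, Billiards in right and isosceles triangles, arXiv:2110.07540.
\bibitem{H} Billiards and orbit closures for rational polygons with holes and
barriers, arXiv:2612.44746.
\bibitem{CHM} Y. Cheung, P. Hubert, H. Masur, Topological dichotomy and strict
ergodicity for translation surfaces, Ergodic Theory Dynam. Systems 28 (2008).
\bibitem{CM} Y. Cheung, H. Masur, Minimal non-ergodic directions on genus-2
translation surfaces, Ergodic Theory Dynam. Systems 26 (2006).
\bibitem{CW} M. Cohen, B. Weiss, Parking garages with optimal dynamics,
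arXiv:1101.3772.
\bibitem{EMM} A. Eskin, M. Mirzakhani, A. Mohammadi, Isolation, equidistribution, and
orbit closures for the $SL(2,\mathbb R)$ action on moduli space, Ann. of Math. 182
(2015).
\bibitem{F} S. Filip, Semisimplicity and rigidity of the Kontsevich--Zorich cocycle,
Invent. Math. 205 (2016).
\bibitem{GF} I. Gottlieb Fenves, Completely parabolic surfaces are Veech,
arXiv:2610.20566.
\bibitem{HS} P. Hubert, T. Schmidt, Veech groups and polygonal coverings, J. Geom.
Phys. 35 (2000).
\bibitem{Kan} H.-J. Kanold, \"Uber eine zahlentheoretische Funktion von Jacobsthal,
Math. Ann. 170 (1967).
\bibitem{KS} R. Kenyon, J. Smillie, Billiards on rational-angled triangles, Comment.
Math. Helv. 75 (2000).
\bibitem{LNZ} A. Larsen, C. Norton, B. Zykoski, Strongly obtuse rational lattice
triangles, Trans. Amer. Math. Soc. 374 (2021).
\bibitem{MS} H. Masur, J. Smillie, Hausdorff dimension of sets of nonergodic measured
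foliations, Ann. of Math. 134 (1991).
\bibitem{Mc1} C. McMullen, Teichm\"uller curves in genus two: the decagon and beyond,
J. Reine Angew. Math. 582 (2005).
\bibitem{Mc2} C. McMullen, Prym varieties and Teichm\"uller curves, Duke Math. J. 133
(2006).
\bibitem{MW} M. Mirzakhani, A. Wright, Full-rank affine invariant submanifolds, Duke
Math. J. 167 (2018).
\bibitem{P} J.-C. Schlage-Puchta, On triangular billiards, Comment. Math. Helv. 76
(2001); arXiv:1105.1629.
\bibitem{SW1} J. Smillie, B. Weiss, Minimal sets for flows on moduli space, Israel J.
Math. 142 (2004).
\bibitem{SW2} J. Smillie, B. Weiss, Veech's dichotomy and the lattice property,
Ergodic Theory Dynam. Systems 28 (2008).
\bibitem{V} W. Veech, Teichm\"uller curves in moduli space, Eisenstein series and an
application to triangular billiards, Invent. Math. 97 (1989).
\bibitem{Vo} Ya. Vorobets, Planar structures and billiards in rational polygons: the
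Veech alternative, Russian Math. Surveys 51 (1996).
\bibitem{W} A. Wright, Cylinder deformations in orbit closures of translation
surfaces, Geom. Topol. 19 (2015).
\end{thebibliography}

\end{document}
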